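\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,mathtools,amssymb,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Zero-free regions for the anti-ferromagnetic Potts model\\
with $11\Delta/7+1$ colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
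\maketitle

\begin{abstract}
For a graph $G=(V,E)$, an integer $k$ and complex weights $w=(w_e)_{e\in E}$, let
$\bZ(G;k,w)$ denote the partition function of the multivariate $k$-state Potts model.
We prove that for every $\Delta\ge2$ there is an open set $U\subset\C$ containing
$[0,1]$ such that $\bZ(G;k,w)\neq0$ whenever $G$ has maximum degree at most $\Delta$,
$k\ge\frac{11}{7}\Delta+1$ and $w\in U^E$. The best previous bounds were
$k\ge\frac{11}{6}\Delta$ and, for $\Delta\ge125$, $k\ge1.809\Delta$. For families of
subexponential growth, such as the subgraphs of $\mathbb{Z}^d$, we obtain the optimal
bound $k\ge\Delta+1$.

In both settings it follows that the number of proper $k$-colourings can be
approximated deterministically in polynomial time.
\end{abstract}

\section{Introduction}

The Potts model gives each vertex of a graph one of $k$ colours and weighs the result
according to its monochromatic edges. For a finite simple graph $G=(V,E)$ and
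$w\in\C^E$, its \emph{partition function} is
\[
\bZ(G;k,w):=\sum_{\phi:V\to[k]}\ \prod_{\substack{uv\in E\\ \phi(u)=\phi(v)}}w_{uv},
\qquad [k]:=\{1,\dots,k\}.
\]
Weights in $[0,1]$ give the \emph{anti-ferromagnetic} model, and $\bZ(G;k,0)$ counts
the proper $k$-colourings. A zero-free neighbourhood of $[0,1]$ that does not depend on
$G$ rules out phase transitions in the sense of Lee and Yang, and it also leads to
deterministic approximation algorithms.

Bencs, Davies, Patel and Regts~\cite{BDPR} found such a neighbourhood for graphs of
maximum degree at most $\Delta$ when $k\ge e\Delta+1$, and asked whether
$k\ge\Delta+1$ is enough. Our main result lowers their constant $e$ to
$11/7\approx1.571$.

\begin{theorem}\label{thm:main}
For every integer $\Delta\ge2$ there is an open set $U\subset\C$ containing $[0,1]$
with the following property. Let $k>\Delta$ be an integer such that
\begin{equation}\label{eq:condition}
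(\Delta-1)\Big(1+\frac{2}{k-\Delta}\Big)\log\Big(1+\frac1{k-\Delta}\Big)\le\frac74,
\end{equation}
as is the case whenever $k\ge\frac{11}{7}\Delta+1$. Then $\bZ(G;k,w)\ne0$ for every
graph $G=(V,E)$ of maximum degree at most $\Delta$ and every $w\in U^E$.
\end{theorem}

Table~\ref{tab:bounds} lists the resulting bounds for small $\Delta$. Our second result
answers the question of~\cite{BDPR} for a class that includes all Euclidean lattices.
For a family $\G$ of graphs, let $b(r)$ be the largest number of vertices in a ball of
radius $r$ in a member of $\G$. The family has \emph{subexponential growth} if
$\frac1r\log b(r)\to0$.

\begin{theorem}\label{thm:growth}
Let $\G$ be a family of graphs of maximum degree at most $\Delta$ and of subexponential
growth. Let $k\ge2$ and $w_0\in[0,1]$ satisfy $k>(1-w_0)\Delta$. Then there is an open
set $U\subset\C$ containing $[w_0,1]$ such that $\bZ(G;k,w)\neq0$ for all
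$G=(V,E)\in\G$ and all $w\in U^E$. In particular, if $k\ge\Delta+1$, then $U$ can be
taken to contain $[0,1]$.
\end{theorem}

\begin{rem}
The bound $k\ge\Delta+1$ cannot be lowered, since $K_{\Delta+1}$ has no proper
$\Delta$-colouring. For subgraphs of $\mathbb{Z}^d$ it reads $k\ge2d+1$, so it covers
five colours on the square lattice. The condition $k>(1-w_0)\Delta$ is the strict form
of the uniqueness condition on the $\Delta$-regular tree~\cite{WXY}.
\end{rem}

\begin{rem}
We do not settle the question of~\cite{BDPR} in full. For graphs of exponential growth
our results leave open those $k\ge\Delta+1$ that violate~\eqref{eq:condition}.
\end{rem}

\begin{table}[ht]
\caption{Numbers of colours from which on a zero-free region is known for all graphs of
maximum degree at most $\Delta$.\label{tab:bounds}}
\begin{center}
\begin{tabular}{lcccccccccc}
\toprule
$\Delta$ &3&4&5&6&7&8&9&10&11&12\\
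\midrule
Bencs et al.~\cite{BDPR} &6&8&11&14&17&20&23&26&29&32\\
Shao and Shi~\cite{SS} &6&8&10&11&13&15&17&19&21&22\\
Theorem~\ref{thm:main} &5&7&9&10&12&14&15&17&18&20\\
\bottomrule
\end{tabular}
\end{center}
\end{table}

\subsection{Related work}

For equal edge weights, the bound of~\cite{BDPR} was improved to $2\Delta$ by Liu,
Sinclair and Srivastava~\cite{LSS}, and to $1.998\Delta$ by Bencs, Berrekkal and
Regts~\cite{BBR}. The closest earlier result is due to Shao and Shi~\cite{SS}. They
showed that coupling independence implies zero-freeness, and reached $k\ge11\Delta/6$,
as well as $k\ge1.809\Delta$ for $\Delta\ge125$. Theorem~\ref{thm:main} needs fewer
colours for every $\Delta\ge3$, and it allows the weights to vary from edge to edge.
Section~\ref{sec:zeros} is a multivariate version of their separator argument, which in
turn uses an averaging idea from~\cite{CFGZZ}. They also report independent work of
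Liu, Wang, Yin, Yoshida, Yu and Zhang on this implication.

More is known about Markov chains. Following progress by Li and Oveis Gharan~\cite{LO}
and by Yang~\cite{Yang}, Boban et al.~\cite{Boban} proved optimal mixing of the Glauber
dynamics for $k\ge(1+\delta)\Delta$ and large $\Delta$. Mizgerd~\cite{Miz} proved rapid
mixing for $k\ge\Delta+2$, and credits concurrent work of Shi and Shao with the same
result. These theorems control correlations in an $\ell^2$ sense, while our zero-free
regions require a bound on the \emph{sum} of the influences on a vertex.

We use one result from this literature, Mizgerd's three-colour inequality
(Lemma~\ref{lem:miz}), and extend it to arbitrary anti-ferromagnetic weights. Two of our
ideas have predecessors in~\cite{Boban}. One is that colour classes are almost
uncorrelated, which is shown there for sums of one-vertex functions of a list colouring
when $\Delta$ is large. The other is to let the induction hypothesis depend on the
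degree. Bounding the number of available colours by convexity goes back at least to Dyer
and Frieze~\cite{DF}. The passage from a spectral gap to spatial mixing on lattices,
which underlies Theorem~\ref{thm:growth}, is classical~\cite{SZ}.

\subsection{Algorithmic applications}

\begin{cor}\label{cor:algorithm}
Fix $\Delta\ge2$, $k$ and a rational $w\in[0,1]$. If $k>\Delta$
satisfies~\eqref{eq:condition}, then there is a deterministic algorithm that, given an
$n$-vertex graph $G$ of maximum degree at most $\Delta$ and $\eps>0$, approximates
$\bZ(G;k,w)$ within a factor $e^{\eps}$ in time polynomial in $n/\eps$. For graphs from
a fixed family of subexponential growth, the same holds whenever $k\ge2$ and
$k>(1-w)\Delta$.
\end{cor}

\begin{proof}
By Theorems~\ref{thm:main} and~\ref{thm:growth}, the polynomial
$z\mapsto\bZ(G;k,1+z(w-1))$ has no zeros in a neighbourhood of $[0,1]$ that is
independent of $G$. Barvinok's interpolation method~\cite[Section 2.2]{Bar} and the
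coefficient algorithm of Patel and Regts~\cite{PR} now apply exactly as in the proof
of~\cite[Corollary 1.2]{BDPR}.
\end{proof}

For counting proper colourings deterministically, the best previous general bounds we
know of are those of Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ}. They require
$k\ge(11/6-\eps_0)\Delta$ with $\eps_0\approx10^{-5}$, or $k\ge1.809\Delta$ and
$\Delta\ge125$. For $\Delta=3$, four colours suffice~\cite{LYZZ}.

\subsection*{Organisation of the paper}

Section~\ref{sec:prelim} introduces the response of a vertex and outlines the proofs.
Section~\ref{sec:zeros} shows that bounded responses exclude zeros, and
Section~\ref{sec:variance} proves two variance inequalities.
Section~\ref{sec:induction} bounds the responses under a numerical condition, which is
verified in Section~\ref{sec:constants}. Theorem~\ref{thm:growth} is proved in
Section~\ref{sec:growth}, which does not depend on the two sections before it.
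Section~\ref{sec:conclusion} discusses what remains open.

\section{Preliminaries, notation and main idea of the proofs}\label{sec:prelim}

Throughout we fix integers $\Delta,k\ge2$ and a number $w_0\in[0,1]$ with
\[
s:=k-(1-w_0)\Delta>0.
\]
We also fix a family $\G$ of graphs of maximum degree at most $\Delta$ that is closed
under taking subgraphs. For Theorem~\ref{thm:main} we take all such graphs and $w_0=0$,
so that $s=k-\Delta$.

An \emph{instance} $\I$ consists of a graph $G=(V,E)\in\G$, weights $w\in[w_0,1]^E$, a
set $W\subseteq V$ of \emph{fixed} vertices and a map $\tau:W\to[k]$. The other vertices
are \emph{free}. Edges between two fixed vertices carry no weight: for $z\in\C^E$ we put
\[
\bZ(\I;z):=\sum_{\substack{\phi:V\to[k]\\ \phi|_W=\tau}}\
\prod_{\substack{uv\in E,\ \{u,v\}\not\subseteq W\\ \phi(u)=\phi(v)}}z_{uv},
\qquad \bZ(\I):=\bZ(\I;w).
\]
We write $\I-X$ for the instance obtained by deleting a vertex or a set of vertices $X$.

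\begin{lemma}\label{lem:delete}
If $v$ is free, then $s\,\bZ(\I-v)\le\bZ(\I)\le k\,\bZ(\I-v)$. Hence $\bZ(\I)>0$, and
deleting an edge at $v$ multiplies $\bZ(\I)$ by a factor in $[1,k/s]$.
\end{lemma}

\begin{proof}
Colour all vertices other than $v$. Without its edges, $v$ would have $k$ colours of
weight $1$. An edge $e$ at $v$ lowers the weight of one colour, by at most $1-w_e$. So
the total weight at $v$ lies in $[s,k]$.
\end{proof}

Thus each instance defines a probability distribution on colourings $\phi$, to which
$\E$, $\Var$ and $\Cov$ refer. Conditioning on the colours of some free vertices is the
same as fixing them. We call $F:[k]^{V\setminus W}\to\mathbb{R}$ \emph{Lipschitz} if
changing one colour changes $F$ by at most $1$. The \emph{response} of a free vertex $v$
is
\[
R(\I,v):=\sup_F\Var\big(\E[F\mid\phi(v)]\big)^{1/2}=\sup_{F,g}\E\big[g(\phi(v))F\big].
\]
Here $F$ is Lipschitz, and $g(\phi(v))$ has mean zero and variance at most $1$. The
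response is at most the number of free vertices.

\begin{lemma}\label{lem:martingale}
Let $u_1,\dots,u_d$ be free vertices. Suppose that $u_i$ has response at most $R_i$ in
every instance obtained by fixing $u_1,\dots,u_{i-1}$. If $F$ is Lipschitz and $\Psi$
depends only on the colours of $u_1,\dots,u_d$, then
\[
\Cov(\Psi,F)^2\le\Var(\Psi)\sum_{i=1}^dR_i^2.
\]
\end{lemma}

\begin{proof}
Put $F_i=\E[F\mid\phi(u_1),\dots,\phi(u_i)]$, so that $\Cov(\Psi,F)=\Cov(\Psi,F_d)$.
The increments $F_i-F_{i-1}$ are orthogonal, and the $i$th has variance at most $R_i^2$.
Now apply the Cauchy--Schwarz inequality.
\end{proof}

The idea behind Theorem~\ref{thm:main} is as follows. Take $w=0$ for simplicity and
delete a vertex $v$. The colour of $v$ affects the remaining graph only through the
events ``no neighbour of $v$ has colour $c$'', and each of these depends on a single
colour class. Different colour classes are almost uncorrelated, so we can treat all
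colours at once in $\ell^2$. Together with Lemma~\ref{lem:martingale} this gives a
recursion of the form $R(v)^2\lesssim M^{-1}\sum_iR(u_i)^2$, where the $u_i$ are the
neighbours of $v$ and $M$ is the expected number of colours available at $v$.

If the neighbourhood of $v$ spans few edges, then $M$ is large. If it spans many, then
fixing the $u_i$ one by one leaves the later ones with few free neighbours, and their
responses are small. The constant $11/7$ comes from balancing these two effects.

\section{From bounded responses to absence of zeros}\label{sec:zeros}

\begin{theorem}\label{thm:transfer}
Let $K\ge1$ and $\kappa\ge k/s$. Suppose that, in every instance, every free vertex of
degree at most $\Delta-1$ has response at most $K$. Then there are
$\eps,\eta>0$, depending only on $\Delta$, $K$ and $\kappa$, such that the following
statements hold whenever $|z_e-w_e|\le\eps$ for all edges $e$. Write
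$Y(\I):=\bZ(\I;z)/\bZ(\I)$.
\begin{enumerate}[label=\textbf{\textup{\Alph*}}]
\item\label{A} For every instance $\I$ we have $Y(\I)\ne0$.
\item\label{B} If $\I^a$ and $\I^b$ differ only in the colour of one fixed vertex, then
$|Y(\I^a)/Y(\I^b)-1|\le\eta$.
\end{enumerate}
\end{theorem}

\subsection{Proof}

We begin with a real estimate. Let $\I^a$ and $\I^b$ differ only in the colour, $a$ or
$b$, of the fixed vertex $v$. We claim that every Lipschitz $F$ satisfies
\begin{equation}\label{eq:CI}
|\E^aF-\E^bF|\le C:=2K\sqrt\Delta\,\kappa^\Delta.
\end{equation}
Let primes refer to $\I^a-v=\I^b-v$. Let $\Psi\in[0,1]$ be the product of $w_{uv}$ over
the free neighbours $u$ of $v$ that have colour $a$. Then
$\E^aF-\E'F=\Cov'(\Psi,F)/\E'\Psi$. Lemma~\ref{lem:delete} gives
$\E'\Psi\ge\kappa^{-\Delta}$. The neighbours of $v$ have degree at most $\Delta-1$ in
$G-v$, so Lemma~\ref{lem:martingale} gives $|\Cov'(\Psi,F)|\le K\sqrt\Delta$. The same
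holds for $b$, and~\eqref{eq:CI} follows.

Put $r_0=\lceil5C\rceil$, $N=\Delta^{r_0+2}$ and $\eta=1/(8N)$. Choose $\eps>0$ with
$((1+\eps)^N-1)\kappa^N\le\eta/10$. A ball of radius at most $r_0$ has at most $N$
vertices and meets at most $N$ edges. We prove \ref{A} and \ref{B} by induction on the
number of free vertices. If there are none, then $Y(\I)=1$.

Let $v$ be any vertex and let $1\le r\le r_0$. Let $B$ be the set of free vertices
within distance $r$ of $v$, and assume that $B\neq\emptyset$. Let $S_r\subseteq B$
consist of those at distance exactly $r$. For $\xi\in[k]^{S_r}$, form $\I_\xi$ by
deleting all vertices at distance less than $r$ from $v$ and fixing $S_r$ according to
$\xi$. This instance has fewer free vertices than $\I$. The edges that carry weight in
it are exactly those with a free endpoint outside $B$. Hence
\[
\bZ(\I;z)=\sum_{\psi\in[k]^B}D_\psi(z)\,\bZ(\I_{\psi|_{S_r}};z),
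\]
where $D_\psi(z)$ is a product of at most $N$ of the variables $z_e$.

Let $\xi_0$ be the constant colouring $1$, and put $h_r(\xi)=Y(\I_\xi)/Y(\I_{\xi_0})$.
By induction, $|h_r-1|\le(1+\eta)^N-1\le1/4$, and changing one colour in $\xi$ changes
$h_r$ by at most $5\eta/4$. We also have $|D_\psi(z)-D_\psi(w)|\le(1+\eps)^N-1$, and
Lemma~\ref{lem:delete} gives $\bZ(\I_\xi)\le\bZ(\I-B)\le s^{-|B|}\bZ(\I)$. Replacing
each $D_\psi(z)$ by $D_\psi(w)$, we therefore obtain
\begin{equation}\label{eq:expand}
\Big|\frac{Y(\I)}{Y(\I_{\xi_0})}-\E\,h_r(\phi|_{S_r})\Big|
\le\frac54\big((1+\eps)^N-1\big)\kappa^N\le\frac\eta8.
\end{equation}
In particular,
\begin{equation}\label{eq:half}
|Y(\I)/Y(\I_{\xi_0})|\ge1/2.
\end{equation}

\subsubsection{Proof of \ref{A}}
Apply~\eqref{eq:half} with $v$ a free vertex and $r=1$.

\subsubsection{Proof of \ref{B}}
Let $v$ be the fixed vertex whose colour changes. If it has no free neighbour, then
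$Y(\I^a)=Y(\I^b)$. Otherwise the construction above applies for every
$r\in\{1,\dots,r_0\}$, and neither $\I_\xi$ nor $h_r$ depends on the colour of $v$.

Choose $\zeta_r\in\C$ with $|\zeta_r|=1$ and $\zeta_r(\E^ah_r-\E^bh_r)\ge0$. The sets
$S_r$ are disjoint, so $\frac{4}{5\eta}\sum_r\Re(\zeta_rh_r)$ is Lipschitz.
By~\eqref{eq:CI},
\[
\sum_{r=1}^{r_0}|\E^ah_r-\E^bh_r|\le\frac{5\eta C}{4}.
\]
Hence $|\E^ah_r-\E^bh_r|\le\eta/4$ for some $r$. For this $r$, \eqref{eq:expand} gives
$|Y(\I^a)-Y(\I^b)|\le\frac\eta2|Y(\I_{\xi_0})|$, and by~\eqref{eq:half} this is at most
$\eta|Y(\I^b)|$. \qed

\section{Two variance inequalities}\label{sec:variance}

\begin{theorem}\label{thm:variance}
The following statements hold in every instance.
\begin{enumerate}[\textup{(i)}]
\item If, for each $c\in[k]$, the real function $f_c$ depends only on the colour class
$\phi^{-1}(c)$, then
\[
\Var\Big(\sum_cf_c\Big)\le\Big(1+\frac2s\Big)\sum_c\Var(f_c).
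\]
\item Put $m=\lceil2k^2/s\rceil$. Let $X\subseteq X'$ be sets of free vertices such that
$X'$ contains all free vertices within distance $m-1$ of $X$. If $f$ depends only on
$\phi|_X$, then
\[
\Var\big(\E[f\mid\phi|_{V\setminus X'}]\big)\le\Big(1-\frac{s}{2k^2}\Big)\Var(f).
\]
\end{enumerate}
\end{theorem}

By Lemma~\ref{lem:delete}, both statements are continuous in $w$. We may therefore
assume that all $w_e$ are positive. We also delete all edges inside $W$. Until
Section~\ref{sec:varproof}, functions are real and defined on \emph{all} maps
$V\to[k]$, whether or not these agree with $\tau$.

\subsection{Proper colourings}

The operators in this subsection are those of Mizgerd~\cite[Section 2]{Miz}. For
$A\subseteq E$, let $\Omega_A$ be the set of proper $k$-colourings of $(V,A)$, and put
$\langle f,g\rangle_A=\sum_{\phi\in\Omega_A}f(\phi)g(\phi)$.

Let $\alpha$ be a pair of colours and let $\phi\in\Omega_A$. Consider the components of
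the subgraph of $(V,A)$ induced by $\phi^{-1}(\alpha)$. The colourings obtained by
swapping the two colours on some of these components form an \emph{$\alpha$-cube} $Q$,
and the $\alpha$-cubes partition $\Omega_A$. Record the two colourings of a component
$C$ by a sign $\xi_C$. On $Q$ we can then write
\[
f=\sum_S\hat f(S)\chi_S,\qquad\chi_S=\prod_{C\in S}\xi_C,
\]
where $S$ runs over the sets of components.

Call a component \emph{movable} if it is a tree and contains no vertex of $W$. If $S$
has a movable member, let $T_S$ be a smallest one, with ties broken by a fixed ordering
of the subsets of $V$, and put $\rho(S)=1/|T_S|$. Otherwise put $T_S=\emptyset$ and
$\rho(S)=0$. Define
\[
\cL^A_\alpha\chi_S=\rho(S)\chi_S,\qquad
\cL^A=\sum_\alpha\cL^A_\alpha,\qquad
\cE^A_v(f)=\sum_\alpha\sum_Q|Q|\sum_{S:\,v\in T_S}\rho(S)^2\hat f(S)^2.
\]
Each $\cL_\alpha^A$ is self-adjoint with spectrum in $[0,1]$. Since
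$|T_S|\rho(S)^2=\rho(S)$, we have $\langle f,\cL^Af\rangle_A=\sum_v\cE_v^A(f)$. We
write $\deg_A$ for degrees in $(V,A)$. The following result is the one we quote.

\begin{lemma}[{Mizgerd~\cite[Lemma 2.2]{Miz}}]\label{lem:miz}
Let $k=3$. For every graph $(V,A)$, with no restriction on its degrees, every
$W\subseteq V$ and every $f$,
\[
\|\cL^Af\|_A^2\ge\frac12\sum_v(3-\deg_Av)\,\cE^A_v(f).
\]
\end{lemma}

In~\cite{Miz} the vertices of $W$ are called marked. The coefficient of a tree $T$ with
edge boundary $\partial T$ appears there as $|T|+2-|\partial T|$, which equals
$\sum_{v\in T}(3-\deg_Av)$. The next lemma repeats the computation
in~\cite[Theorem 2.1]{Miz}, keeping track of $W$ and of the individual degrees.

\begin{lemma}\label{lem:hard}
For every $k\ge2$ we have
$\|\cL^Af\|_A^2\ge\frac12\sum_v(k-\deg_Av)\,\cE^A_v(f)$.
\end{lemma}

\begin{proof}
If $\alpha\cap\beta=\emptyset$, then $\cL^A_\alpha$ and $\cL^A_\beta$ commute, so
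$\langle\cL^A_\alpha f,\cL^A_\beta f\rangle_A\ge0$. Letting $\Gamma$ run over the
triples of colours, we get
\[
\|\cL^Af\|_A^2\ge\sum_\Gamma\Big\|\sum_{\alpha\subset\Gamma}\cL^A_\alpha f\Big\|_A^2
-(k-3)\sum_\alpha\|\cL^A_\alpha f\|_A^2.
\]
For each $\Gamma$, fix $\phi^{-1}(\Gamma)$ and the colours outside this set, and apply
Lemma~\ref{lem:miz} to the subgraph it induces. Consider a term
$|Q|\rho(S)^2\hat f(S)^2$ of an $\alpha$-cube, with $T=T_S\neq\emptyset$. Let $e_c$ be
the number of edges of $A$ from $T$ to vertices of colour $c$. The term receives the
total coefficient
\[
\sum_{c\notin\alpha}\frac{|T|+2-e_c}{2}-(k-3)
=\frac{(k-2)|T|+2-|\partial T|}{2}=\frac12\sum_{v\in T}(k-\deg_Av),
\]
where the last step uses that $T$ has $|T|-1$ edges.
\end{proof}

\subsection{Adding one edge}

The next lemma is what allows us to pass to arbitrary weights.

\begin{lemma}\label{lem:edge}
Let $e=uv\notin A$ and $A'=A\cup\{e\}$. Then
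\[
\|\cL^Af-\cL^{A'}f\|_{A'}^2\le
\frac12\sum_{x\in\{u,v\}}\big(\cE_x^A(f)-\cE_x^{A'}(f)\big).
\]
\end{lemma}

\begin{proof}
At $\phi\in\Omega_{A'}$, the values $\cL^A_\alpha f(\phi)$ and
$\cL^{A'}_\alpha f(\phi)$ can differ only for $\alpha=\{\phi(u),\phi(v)\}$. Moreover,
$\alpha$-cubes in which $u$ or $v$ has its colour outside $\alpha$ contribute equally to
$\cE_x^A$ and $\cE_x^{A'}$ for $x\in\{u,v\}$. So it suffices to compare the
contributions of one $\alpha$-cube $Q$ of $A$ in which both $u$ and $v$ have colours in
$\alpha$.

The set $Q'=Q\cap\Omega_{A'}$ is either empty, in which case there is nothing to prove,
or an $\alpha$-cube of $A'$. By orthogonality we may treat separately each set $S$ of
components that avoid $u$ and $v$. Fix such an $S$ and put $\rho=\rho(S)$.

Suppose first that $u$ and $v$ lie in the same component $C$. Then $Q'=Q$, and $C$ is
not movable for $A'$. Put $\rho_1=\rho(\{C\})$ and $f_1=\hat f(S\cup\{C\})$. If
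$\rho_1\le\rho$, the left side receives nothing. Otherwise it receives
$|Q|(\rho_1-\rho)^2f_1^2$, while the right side receives $|Q|\rho_1^2f_1^2$.

Now suppose that $u\in C_1$ and $v\in C_2$ with $C_1\neq C_2$. Choose their signs so
that $Q'=\{\xi_1=\xi_2\}$, and note that $|Q'|=|Q|/2$. The part of $f$ that belongs to
$S$ has the form
\[
\chi_S\,(f_0+f_1\xi_1+f_2\xi_2+f_{12}\xi_1\xi_2).
\]
Put $\rho_i=\rho(\{C_i\})$. Let $\rho_{12}$ be the corresponding number for the merged
component $C$ of $A'$. It equals $\rho_1\rho_2/(\rho_1+\rho_2)$ if $\rho_1\rho_2>0$,
and is zero otherwise. After division by $|Q'|$, the left side receives
\[
\big(\max(\rho,\rho_1,\rho_2)-\rho\big)^2f_{12}^2+y^2,
\]
where
\[
y=\max(\rho,\rho_1)f_1+\max(\rho,\rho_2)f_2-\max(\rho,\rho_{12})(f_1+f_2).
\]
The first summand is at most the contribution of $f_{12}$ to the right side.

Put $x_i=\rho_if_i$ if $\rho_i>\rho$, and $x_i=0$ otherwise. Put
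$\bar x=\rho_{12}(f_1+f_2)$ if $T_{S\cup\{C\}}=C$, and $\bar x=0$ otherwise. The
remaining contribution to the right side is at least $x_1^2+x_2^2-\bar x^2$. We show
that this is at least $y^2$.

If $T_{S\cup\{C\}}=C$, then $\rho_1,\rho_2>\rho_{12}\ge\rho$. Hence
$\bar x=(\rho_2x_1+\rho_1x_2)/(\rho_1+\rho_2)$ lies between $x_1$ and $x_2$, and
$y=x_1+x_2-\bar x$. Therefore
\[
x_1^2+x_2^2-\bar x^2-y^2=-2(\bar x-x_1)(\bar x-x_2)\ge0.
\]
If $T_{S\cup\{C\}}\ne C$, then $\rho_{12}\le\rho$. In this case
$y=\lambda_1x_1+\lambda_2x_2$, where $\lambda_i=1-\rho/\rho_i$ if $\rho_i>\rho$ and
$\lambda_i=0$ otherwise. If both $\lambda_i$ are positive, then
$\lambda_1+\lambda_2=2-\rho/\rho_{12}\le1$. So $\lambda_1+\lambda_2\le1$ always holds,
and $y^2\le x_1^2+x_2^2$.
\end{proof}

\subsection{Arbitrary weights}

We use the standard edge representation of the model~\cite{WSK}. Put
$\pi(A)=\prod_{e\in A}(1-w_e)\prod_{e\notin A}w_e$. The weight of a colouring $\phi$ is
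\[
\mu(\phi):=\prod_{\substack{uv\in E\\ \phi(u)=\phi(v)}}w_{uv}
=\sum_{A:\,\phi\in\Omega_A}\pi(A).
\]
Given $\phi$, the summands define a random set $A$, which contains each bichromatic edge
$e$ independently with probability $1-w_e$. Let $\cL_\alpha f(\phi)$ be the mean of
$\cL^A_\alpha f(\phi)$ over this random set, and put
\[
\cL=\sum_\alpha\cL_\alpha,\qquad
\langle f,g\rangle=\sum_\phi\mu(\phi)f(\phi)g(\phi),\qquad
\cE_v(f)=\sum_A\pi(A)\cE_v^A(f).
\]
We have $\langle f,\cL_\alpha g\rangle=\sum_A\pi(A)\langle f,\cL^A_\alpha g\rangle_A$.
So $\cL_\alpha$ is self-adjoint with spectrum in $[0,1]$, and
$\langle f,\cL f\rangle=\sum_v\cE_v(f)$.

If $\alpha\cap\beta=\emptyset$, then $\cL_\alpha$ and $\cL_\beta$ commute. Indeed, fix
$\phi^{-1}(\alpha)$, $\phi^{-1}(\beta)$ and all other colours. The weight $\mu$ is then a
product over these two sets, and each operator acts on its own factor.

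\begin{proposition}\label{prop:gap}
For every $f$ we have $\|\cL f\|^2\ge\frac s2\langle f,\cL f\rangle$.
\end{proposition}

\begin{proof}
For $e\notin A$, write $A+e=A\cup\{e\}$ and $\pi_e(A)=\pi(A)+\pi(A+e)$. For each $\phi$,
we bound the variance of $\cL^Af(\phi)$ over the random set $A$ by the Efron--Stein
inequality. Summing against $\mu(\phi)$ gives
\[
\|\cL f\|^2\ge\sum_A\pi(A)\|\cL^Af\|_A^2
-\sum_ew_e(1-w_e)\sum_{A\not\ni e}\pi_e(A)\|\cL^Af-\cL^{A+e}f\|_{A+e}^2.
\]
We apply Lemmas~\ref{lem:hard} and~\ref{lem:edge}, omitting the argument $f$:
\[
2\|\cL f\|^2\ge\sum_v\Big(k\,\cE_v-\sum_{e\ni v}(1-w_e)\sum_{A\not\ni e}\pi_e(A)
\big[\cE_v^{A+e}+w_e(\cE_v^A-\cE_v^{A+e})\big]\Big).
\]
The innermost sum equals $\cE_v$, and $k-\sum_{e\ni v}(1-w_e)\ge s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:variance}}\label{sec:varproof}

Multiplying $\chi_S$ by the sign of a component that meets $W$ does not change
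$\rho(S)$. Hence $\cL_\alpha$ preserves the space of functions that vanish unless
$\phi|_W=\tau$. We identify functions on the instance with members of this space. On it,
$\langle f,g\rangle$ is a constant multiple of $\E[fg]$.

Constants lie in the kernel of $\cL$ on this space. Conversely, suppose that $\cL f=0$.
We have $\pi(\emptyset)>0$, and for $A=\emptyset$ every free vertex is movable. So $f$ is
unchanged by recolouring any free vertex, and is therefore constant. By
Proposition~\ref{prop:gap}, $\cL$ is invertible on the functions of mean zero, and its
eigenvalues there are at least $s/2$.

For (i), assume that each $f_c$ has mean zero, and write $f:=\sum_cf_c=\cL h$ with $h$
of mean zero. Put $h_c=\sum_{\alpha\ni c}\cL_\alpha h$. Since $\cL_\alpha f_c=0$ for
$c\notin\alpha$, we have
\[
\|f\|^2=\sum_c\langle f_c,\cL h\rangle=\sum_c\langle f_c,h_c\rangle
\le\Big(\sum_c\|f_c\|^2\Big)^{1/2}\Big(\sum_c\|h_c\|^2\Big)^{1/2}.
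\]
Disjoint pairs satisfy $\langle\cL_\alpha h,\cL_\beta h\rangle\ge0$. Therefore
\begin{align*}
\sum_c\|h_c\|^2
&=\sum_{\alpha,\beta}|\alpha\cap\beta|\,\langle\cL_\alpha h,\cL_\beta h\rangle
\le\|\cL h\|^2+\sum_\alpha\|\cL_\alpha h\|^2\\
&\le\|f\|^2+\langle h,\cL h\rangle\le\Big(1+\frac2s\Big)\|f\|^2,
\end{align*}
and (i) follows.

For (ii), assume that $f$ has mean zero and put $f'=\E[f\mid\phi|_{V\setminus X'}]$.
Then
\[
\frac s2\|f\|^2\le\langle f,\cL f\rangle
=\sum_A\pi(A)\sum_\alpha\sum_Q|Q|\sum_S\rho(S)\hat f(S)^2.
\]
By Parseval's identity, the terms with $|T_S|>m$ contribute at most
$\binom k2\|f\|^2/m\le\frac s4\|f\|^2$. In any other non-zero term, $T_S$ meets $X$,
because $f$ depends on its sign. Then $T_S\subseteq X'$, so $\widehat{f'}(S)=0$. These
terms thus contribute at most $\binom k2\|f-f'\|^2$. We conclude that
\[
\|f\|^2-\|f'\|^2=\|f-f'\|^2\ge\frac{s}{2k^2}\|f\|^2. \tag*{\qed}
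\]

\section{An induction for Theorem~\ref{thm:main}}\label{sec:induction}

In this section and the next we take $w_0=0$, so that $s=k-\Delta\ge1$. Put
$\lambda=\log(1+1/s)$.

\begin{theorem}\label{thm:induction}
Suppose that $\Theta\in(0,1)$ is such that, for all $d\in\{1,\dots,\Delta-1\}$ and all
real $t\in[0,\Delta-1]$,
\begin{equation}\label{eq:theta}
\Big(1+\frac2s\Big)\frac{(1-e^{-\lambda d})(\Delta-1-t)}{s+1+d}\,
\exp\Big(\frac{\lambda d\,(s+1+t)}{s+1+d}\Big)\le\Theta.
\end{equation}
Put $K_0=2/(1-\sqrt\Theta)$. Let $v$ be a free vertex of an instance $\I$. If $v$ has
degree at most $\Delta-1$ and has $d$ free neighbours, then
\[
R(\I,v)\le1+K_0\sqrt d.
\]
\end{theorem}

\subsection{Proof}

We use induction on the number of free vertices. Let $F$ be Lipschitz, and let
$g(\phi(v))$ have mean zero and variance at most $1$. Let $F_0$ be obtained from $F$ by
setting the colour of $v$ to $1$. Then $F_0$ is Lipschitz and $|F-F_0|\le1$, so
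\begin{equation}\label{eq:source}
\E[gF]\le1+\E[gF_0].
\end{equation}
If $d=0$, then $\E[gF_0]=0$ and we are done. This includes the base case.

Otherwise let $u_1,\dots,u_d$ be the free neighbours of $v$. Let $t_i$ be the number of
neighbours of $u_i$ among $u_1,\dots,u_{i-1}$, and put $t=\frac1d\sum_it_i$. Primes will
refer to the instance $\I-v$. For $c\in[k]$ define
\[
\theta_c=\prod_{\substack{x\in W,\ xv\in E\\ \tau(x)=c}}w_{xv},\qquad
\Psi_c=\prod_{i:\,\phi(u_i)=c}w_{u_iv},\qquad
P_c=\E'\Psi_c,\qquad M=\sum_c\theta_cP_c.
\]
In $\I$, the vertex $v$ has colour $c$ with probability $\theta_cP_c/M$. As in
Lemma~\ref{lem:delete}, we have $M\ge s+1\ge2$ and $\ell:=\sum_c\theta_c\ge s+1+d$.

\subsubsection{Available colours}

We claim that
\begin{equation}\label{eq:available}
P_c\ge e^{-\lambda d}\quad\text{for all }c,\qquad
M\ge(s+1+d)\exp\Big(-\frac{\lambda d\,(s+1+t)}{s+1+d}\Big).
\end{equation}
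Draw $\phi$ from $\I-v$. Then resample the colours of $u_1,\dots,u_d$ in this order,
each from its conditional distribution given all other current colours. The resulting
colouring has the same distribution as $\phi$.

Condition on $\phi$. Let $\beta_i(c)$ be the product of $w_{u_ix}$ over the neighbours
$x\notin\{v,u_1,\dots,u_{i-1}\}$ of $u_i$ with $\phi(x)=c$. Then
\[
B_i:=\sum_c\beta_i(c)\ge k-(\Delta-1-t_i)=s+1+t_i.
\]
When $u_i$ is resampled, colour $c$ has weight at most $\beta_i(c)$, and the total
weight is at least $B_i-t_i$. So, whatever happened in the earlier steps, $u_i$ receives
colour $c$ with probability at most $p_i(c):=\beta_i(c)/(B_i-t_i)$. These numbers depend
only on $\phi$ and satisfy
\[
p_i(c)\le\frac1{s+1},\qquad\sum_cp_i(c)\le\frac{s+1+t_i}{s+1}.
\]
We have $\Psi_c=1$ if no $u_i$ has colour $c$. By concavity of the logarithm,
$1-p\ge e^{-(s+1)\lambda p}$ for $0\le p\le1/(s+1)$. Hence
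\[
P_c\ge\E'\prod_i\big(1-p_i(c)\big)
\ge\E'\exp\Big(-(s+1)\lambda\sum_ip_i(c)\Big)\ge e^{-\lambda d}.
\]
Jensen's inequality with the weights $\theta_c/\ell$, together with $\theta_c\le1$, now
gives
\[
M\ge\ell\exp\Big(-\frac\lambda\ell\sum_i(s+1+t_i)\Big).
\]
The right side increases with $\ell$, which proves~\eqref{eq:available}.

\subsubsection{The recursion}

Put $\Psi=M^{-1}\sum_cg(c)\theta_c\Psi_c$. Then $\E'\Psi=\E g=0$ and
$\E[gF_0]=\Cov'(\Psi,F_0)$. The function $\Psi_c$ depends only on the class of colour
$c$. It takes values in $[0,1]$, so $\Var'(\Psi_c)\le P_c(1-P_c)$. By
Theorem~\ref{thm:variance}(i) and~\eqref{eq:available},
\[
\Var'(\Psi)\le\Big(1+\frac2s\Big)\sum_c\frac{g(c)^2\theta_c^2P_c(1-P_c)}{M^2}
\le\Big(1+\frac2s\Big)\frac{1-e^{-\lambda d}}{M}.
\]
In the second step we used $\theta_c\le1$ and $\sum_cg(c)^2\theta_cP_c/M\le1$. It
follows that $\Var'(\Psi)\le4$. By~\eqref{eq:available} and~\eqref{eq:theta}, it also
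follows that $\Var'(\Psi)(\Delta-1-t)\le\Theta$.

Consider an instance obtained from $\I-v$ by fixing $u_1,\dots,u_{i-1}$. In it, $u_i$
has degree at most $\Delta-1$ and has at most $\Delta-1-t_i$ free neighbours. By
induction, its response is at most $1+K_0\sqrt{\Delta-1-t_i}$.
Lemma~\ref{lem:martingale} and the triangle inequality in $\mathbb{R}^d$ give
\[
\E[gF_0]\le\Var'(\Psi)^{1/2}\Big(\sqrt d+K_0\sqrt{d(\Delta-1-t)}\Big)
\le\sqrt d\,\big(2+K_0\sqrt\Theta\big)=K_0\sqrt d.
\]
Together with~\eqref{eq:source}, this completes the induction. \qed

\section{Finding constants for Theorem~\ref{thm:main}}\label{sec:constants}

\begin{proposition}\label{prop:constants}
If $k>\Delta$ satisfies~\eqref{eq:condition}, then~\eqref{eq:theta} holds with
\[
\Theta=\frac{e^{7/4}-1}{7e/4}=0.9994\ldots<1.
\]
Moreover, every $k\ge\frac{11}7\Delta+1$ satisfies~\eqref{eq:condition}.
\end{proposition}

\begin{proof}
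Put $D=(1+2/s)(\Delta-1)$ and $y=\lambda d$. Condition~\eqref{eq:condition} says that
$\lambda D\le7/4$, so $0<y\le7/4$. We have $(1+2/s)(\Delta-1-t)\le D-t$. Using
$x\le e^{x-1}$ with $x=y(D-t)/(s+1+d)$, we bound the left side of~\eqref{eq:theta} by
\[
\frac{1-e^{-y}}{y}\exp\Big(y\,\frac{s+1+D}{s+1+d}-1\Big).
\]
Since $\nu:=\lambda(s+1)\ge1$ and $y\le7/4$,
\[
\frac{s+1+D}{s+1+d}\le\frac{\nu+7/4}{\nu+y}\le\frac{11}{4(1+y)}.
\]
So the left side of~\eqref{eq:theta} is at most
\[
H(y):=\frac{1-e^{-y}}{y}\exp\Big(\frac{11y}{4(1+y)}-1\Big).
\]
As $H(7/4)=\Theta$, it remains to show that $H$ is increasing on $(0,7/4]$. By
logarithmic differentiation, this amounts to
\begin{equation}\label{eq:monotone}
(1+y)^2\Big(\frac1y-\frac1{e^y-1}\Big)\le\frac{11}4.
\end{equation}
For $0<y\le7/4$, the partial fraction expansion gives
\[
\frac1y-\frac1{e^y-1}=\frac12-\sum_{n\ge1}\frac{2y}{y^2+4\pi^2n^2}
\le\frac12-\frac y{12}+\frac{y^3}{720}\le\frac12-0.079y.
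\]
The function $(1+y)^2(\frac12-0.079y)$ has derivative $(1+y)(0.921-0.237y)$, which is
positive on $[0,7/4]$. Its value at $7/4$ is less than $2.74$, so~\eqref{eq:monotone}
holds.

Finally, if $k\ge\frac{11}7\Delta+1$, then $\Delta-1\le\frac74(s-\frac32)$. By convexity
of $1/x$ we have $\lambda\le\frac12(\frac1s+\frac1{s+1})$. Hence
\[
\Big(s-\frac32\Big)\Big(1+\frac2s\Big)\lambda
\le\Big(s+\frac12-\frac3s\Big)\frac{s+1/2}{s(s+1)}\le1,
\]
which gives~\eqref{eq:condition}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:constants} and Theorem~\ref{thm:induction}, the hypothesis of
Theorem~\ref{thm:transfer} holds with $K=1+K_0\sqrt\Delta$ and $\kappa=\Delta+1$. These
numbers do not depend on $k$, so neither does the resulting $\eps$. Let $U$ be the open
$\eps$-neighbourhood of $[0,1]$. Every point of $U^E$ is coordinatewise within $\eps$ of
a point of $[0,1]^E$, so statement~\ref{A} with $W=\emptyset$ gives the theorem.
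\end{proof}

\section{Improvements for graphs of subexponential growth}\label{sec:growth}

We return to general $w_0$. Closing a family under subgraphs does not increase $b(r)$.
Theorem~\ref{thm:growth} therefore follows from Theorem~\ref{thm:transfer} and the next
result, with $U$ the open $\eps$-neighbourhood of $[w_0,1]$.

\begin{theorem}\label{thm:growthresponse}
If $\G$ has subexponential growth, then $R(\I,v)$ is bounded uniformly over all
instances $\I$ and all free vertices $v$.
\end{theorem}

\begin{proof}
Let $m=\lceil2k^2/s\rceil$. By the growth assumption, there is an integer $j$ such that
$r:=jm$ satisfies
\[
b(r+1)\Big(1-\frac s{2k^2}\Big)^j\le\frac14.
\]
Let $K_n<\infty$ be the supremum of the responses in instances with at most $n$
vertices. Take such an instance, a free vertex $v$, and functions $F$ and $g$ as in the
definition of $R(\I,v)$.

Let $B_i$ be the set of free vertices within distance $i$ of $v$, and put
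$g_i=\E[g\mid\phi|_{V\setminus B_i}]$. The function $g_i$ depends only on the colours in
$B_{i+1}\setminus B_i$. Theorem~\ref{thm:variance}(ii), with $X=B_{i+1}\setminus B_i$
and $X'=B_{i+m}$, gives $\Var(g_{i+m})\le(1-\frac s{2k^2})\Var(g_i)$. Hence
$b(r+1)\Var(g_r)\le1/4$.

Let $F_0$ be obtained from $F$ by setting all colours in $B_r$ to $1$. Then $F_0$ is
Lipschitz and $|F-F_0|\le b(r)$. Applying Lemma~\ref{lem:martingale} to the vertices of
$B_{r+1}\setminus B_r$, we get
\[
\E[gF]\le b(r)+\Cov(g_r,F_0)\le b(r)+\sqrt{b(r+1)\Var(g_r)}\,K_n\le b(r)+\frac{K_n}2.
\]
So $K_n\le2b(r)$ for all $n$.
\end{proof}

\section{Concluding remarks and questions}\label{sec:conclusion}

We have obtained a zero-free neighbourhood of $[0,1]$ for all graphs when
$k\ge\frac{11}7\Delta+1$, and for graphs of subexponential growth when $k\ge\Delta+1$.
By Theorem~\ref{thm:transfer}, a positive answer to the following question would settle
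the question of~\cite{BDPR}.

\begin{question}
Let $k\ge\Delta+1$. Are the responses bounded uniformly over all instances of maximum
degree at most $\Delta$?
\end{question}

Theorem~\ref{thm:variance} holds on every such instance, so correlations decay
exponentially with distance in the whole range $k\ge\Delta+1$. However, the rate that we
prove is too slow to compensate for the growth of a general graph.

The recursion of Section~\ref{sec:induction} is wasteful even on trees. It charges for
the whole variance of $\Psi_c$, although on a tree only the part that is linear in the
neighbours matters for a sum of one-vertex functions. Removing this loss in graphs with
many $4$-cycles seems to us the main obstacle to reaching $k\ge(1+\delta)\Delta$.

\end{document}
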